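\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\lcm}{lcm}

\newtheorem{introthm}{Theorem}
\newtheorem{introque}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Systolic inequalities for Sasakian manifolds]
{On systolic inequalities for Sasakian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

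\subjclass[2020]{Primary 53C25, 14E30, Secondary 53C22, 53D10.}

\begin{abstract}
We prove that a closed Sasakian manifold of dimension $2n-1$ with non-negative total transverse scalar curvature has a closed Reeb orbit of period at most $C_n\vol^{1/n}$, where $C_n$ depends only on $n$. This answers Gromov's question on the shortest closed geodesic for Sasakian metrics of non-negative total scalar curvature, in particular for all Sasaki--Einstein manifolds. On the link of an isolated klt singularity, the inequality holds for every Sasakian contact form, with no curvature assumption. The proof uses the minimal model program.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A systolic inequality bounds the length of a shortest closed trajectory in terms of the volume. In~\cite{Gro83}, Gromov proved such an inequality for non-contractible loops on essential manifolds. He also asked whether the topological assumption can be removed if contractible geodesics are allowed.

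\begin{introque}\label{que:gromov}
Does a closed Riemannian manifold $(M,g)$ of dimension $m$ have a non-constant closed geodesic of length at most $C\Vol(M,g)^{1/m}$, where $C$ depends only on $m$?
\end{introque}

In~\cite{Cro88}, Croke gave a positive answer for the $2$-sphere. In all dimensions, bounds of this form hold for geodesic loops, by Sabourau~\cite{Sab04}, and for stationary geodesic nets, by Nabutovsky and Rotman~\cite{NR04}. These objects need not be closed geodesics.

The problem has a counterpart in contact geometry, developed by \'Alvarez Paiva and Balacheff~\cite{APB14}. Let $\eta$ be a contact form on a closed manifold $M$ of dimension $2n-1$, and let $T(\eta)$ be the smallest period of a closed Reeb orbit. The contact volume and the \emph{systolic ratio} are
\[
\vol(\eta):=\int_M\eta\wedge(d\eta)^{n-1}
\qquad\text{and}\qquad
\rho(\eta):=\frac{T(\eta)^n}{\vol(\eta)}.
\]
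In~\cite{Vit00}, Viterbo bounded $\rho$ in terms of $n$ for boundaries of convex bodies. In~\cite{AB23}, Abbondandolo and Benedetti showed that Zoll contact forms are local maximizers of $\rho$. Without further assumptions there is no bound. Abbondandolo, Bramham, Hryniewicz, and Salom\~ao proved that $\rho$ is unbounded on the standard contact $3$-sphere~\cite{ABHS18}, and Sa\u{g}lam extended this to arbitrary dimension~\cite{Sag21}. Symmetry can restore the inequality. In~\cite{Via24}, Vialaret proved one for invariant contact forms on Seifert $3$-manifolds of non-zero Euler number, with a constant that depends on the Euler number.

The two problems meet on Sasakian manifolds, whose Reeb orbits are geodesics. This class contains infinitely many families of Einstein manifolds of positive curvature, with volumes tending to zero~\cite{BG08}. It is therefore natural to ask the following.

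\begin{introque}\label{que:contact}
Is the systolic ratio of a Sasaki--Einstein manifold bounded in terms of its dimension? For which Sasakian manifolds does such a bound hold?
\end{introque}

To our knowledge, both questions were open for Sasaki--Einstein manifolds in every dimension $2n-1\geq 5$. Our first theorem applies to every closed Sasakian manifold. We write $\overline{S}$ for the average of the transverse scalar curvature, which is a positive constant multiple of the average Webster scalar curvature.

\begin{introthm}\label{thm:main}
Let $n\geq 2$ be an integer. There exist positive constants $b_n$ and $C_n$, depending only on $n$, such that every closed Sasakian manifold $(M,\eta,J)$ of dimension $2n-1$ satisfies
\[
T(\eta)\left(\vol(\eta)^{-1/n}+b_n\overline{S}\right)\leq C_n.
\]
In particular, if $\overline{S}\geq 0$, then $\rho(\eta)\leq C_n^n$.
\end{introthm}

There is no pointwise assumption on the curvature, and the Reeb flow may be irregular. In Section~\ref{sec:ex}, we show that the curvature term cannot be omitted, even on topological spheres, and that the best bound for $\rho$ tends to infinity along a sequence of dimensions. In dimension three, the best bound under the assumption $\overline{S}\geq 0$ is $6/5$.

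Our second theorem answers Question~\ref{que:gromov} for a class of metrics which contains all Sasaki--Einstein metrics.

\begin{introthm}\label{thm:gromov}
Let $n\geq 2$ be an integer. There exists a constant $C'_n$, depending only on $n$, with the following property. Let $(M,g)$ be a closed Sasakian manifold of dimension $2n-1$ with $\int_M\Scal_g\geq 0$. Then $M$ has a simple closed geodesic of length at most
\[
C'_n\min\left\{\Vol(M,g)^{\frac{1}{2n-1}},\ \Vol(M,g)^{\frac1n}\right\}.
\]
\end{introthm}

For small volume, this is stronger than the bound in Question~\ref{que:gromov}. Our third theorem replaces the curvature assumption with a condition on the contact structure. It applies to the standard contact sphere and to the contact structure of any Sasaki--Einstein manifold. Thus, on these contact manifolds, the large systolic ratios of~\cite{ABHS18,Sag21} cannot be achieved by Sasakian forms.

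\begin{introthm}\label{thm:links}
Let $(M,\mathcal{D})$ be the cooriented contact link of an isolated klt singularity of dimension $n\geq 2$. Then every Sasakian contact form $\eta$ defining $\mathcal{D}$ satisfies $\rho(\eta)\leq C_n^n$.
\end{introthm}

The three theorems are deduced from an inequality in projective geometry. For an ample $\qq$-divisor $L$ on a normal projective variety $V$, we denote by $e(L)$ the largest Cartier index of $L$ at a point of $V$. We denote by $\Delta_L$ the orbifold boundary of $L$ (see Definition~\ref{def:index}).

\begin{introthm}\label{thm:alg}
Let $n\geq 2$ be an integer. There exist positive constants $a_n$ and $c_n$, depending only on $n$, with the following property. Let $V$ be a normal projective variety of dimension $n-1$ and let $L$ be an ample $\qq$-divisor on $V$. Set
\[
e:=e(L)\qquad\text{and}\qquad
\mu:=-\frac{(K_V+\Delta_L)\cdot L^{n-2}}{L^{n-1}}.
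\]
Then
\[
c_n\left(e^nL^{n-1}\right)^{-1/n}+\frac{\mu}{e}\leq a_n.
\]
In particular, if $\mu\geq 0$, then $L^{n-1}\geq (c_n/a_n)^n\,e^{-n}$.
\end{introthm}

The evident bound is $L^{n-1}\geq r^{1-n}$, where $r$ is the least common multiple of the local indices. It does not suffice, since the shortest Reeb orbit only detects the largest local index. The exact exponent of $e$ is also needed. When an irregular Reeb field is approximated by periodic ones, $e$ tends to infinity, and a bound with a larger exponent gives nothing in the limit.

We briefly describe the proof. We pass from $V$ to its projective orbifold cone and consider $e$ times the divisor at infinity. This divisor has volume $e^nL^{n-1}$. Its Cartier index is not bounded. However, the bound on the local indices forces each of its non-zero orders of vanishing to be at least one. This allows us to round an adjoint divisor to an integral one at a controlled cost. We then apply Birkar's theorems on the boundedness of Fano varieties~\cite{Bir21} and on effective birationality~\cite{Bir23}, which are the deep inputs of the article. Finally, the Khovanskii--Teissier inequality turns the volume bound into an estimate involving a single intersection number with the canonical divisor. This is why only the average curvature appears.

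Divisors with coefficients bounded away from zero are already studied in~\cite[Section 4]{Bir23}. Birkar's theorem was applied to projective orbifold cones by Zhuang and by Xu and Zhuang~\cite{Zhu24,XZ24}, who assume a lower bound on the local volume and prove boundedness. Here, the lower bound on the volume is the conclusion.

Our constants come from Birkar's theorems, and we do not make them explicit. We do not answer Question~\ref{que:gromov} for arbitrary Sasakian metrics of negative total scalar curvature.

\section{Preliminaries}

This section collects the facts that we need about orbifold cones, Sasakian manifolds, and the minimal model program. Varieties are defined over $\cc$. Manifolds are connected, and $n\geq 2$ throughout. A $\qq$-divisor is called Cartier at a point if it is the divisor of a rational function near that point.

\subsection{Orbifold cones}

In this subsection, we compute the intersection numbers and the local indices of a projective orbifold cone. General references are~\cite{Dem88,Kol04}.

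\begin{definition}\label{def:index}
Let $V$ be a normal projective variety of dimension $n-1$, and let $L$ be an ample $\qq$-Cartier $\qq$-divisor on $V$. Write $L=\sum_D\frac{p_D}{q_D}D$, where $D$ runs over the prime divisors, $q_D\geq 1$, and the fractions are in lowest terms. The \emph{orbifold boundary} of $L$ is
\[
\Delta_L:=\sum_D\left(1-\frac{1}{q_D}\right)D.
\]
For a closed point $x\in V$, let $e_x$ be the smallest positive integer for which $e_xL$ is Cartier at $x$. We set $e(L):=\max_x e_x$.

Let $R:=\bigoplus_{k\geq 0}H^0(V,\lfloor kL\rfloor)u^k$. The \emph{affine orbifold cone} is $\Spec R$. The \emph{projective orbifold cone} is $Z:=\Proj R[t]$, where $\deg u=\deg t=1$. It is a normal projective variety of dimension $n$. The \emph{divisor at infinity} $H:=\{t=0\}$ is an ample $\qq$-Cartier prime divisor isomorphic to $V$.
\end{definition}

In the next lemma, the canonical divisors need not be $\qq$-Cartier. They are regarded as cycles and are only intersected with $\qq$-Cartier divisors. Part (3) is an instance of the principle that a pointwise bound on the orders of local groups controls the denominators of all divisorial orders. The same principle is used for log discrepancies in~\cite[\S 2.3]{Mor21}.

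\begin{lemma}\label{lem:cone}
In the setting of Definition~\ref{def:index}, the following statements hold:
\begin{enumerate}
\item $H^n=L^{n-1}$,
\item $(K_Z+H)\cdot H^{n-1}=(K_V+\Delta_L)\cdot L^{n-2}$, and
\item for every prime divisor $E$ over $Z$, either $\ord_E(H)=0$ or $\ord_E(H)\geq 1/e(L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $z:=t/u$. The complement of the vertex in $Z$ is
\[
Z^\circ=\Spec_V\bigoplus_{k\geq 0}\mathcal{O}_V(\lfloor -kL\rfloor)z^k.
\]
The projection $p\colon Z^\circ\rightarrow V$ is equidimensional, so Weil divisors can be pulled back. The divisor $H$ is its zero section. Over each prime divisor $D\subset V$ lies a unique prime divisor $\widetilde{D}\subset Z^\circ$. Its valuation is monomial in a local equation of $D$ and in $z$, with weights $q_D$ and $-p_D$. Hence,
\[
p^*D=q_D\widetilde{D}\qquad\text{and}\qquad{\rm div}(z)=H-p^*L.
\]
In particular, $H|_H\sim_\qq L$, which gives (1).

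Let $\alpha$ be a non-zero rational top form on $V$. Since the valuation of $\widetilde{D}$ is monomial, the form $\alpha\wedge dz/z$ has order $q_D(\ord_D\alpha+1)-1$ along $\widetilde{D}$. It has a simple pole along $H$ and no other horizontal zeros or poles. Therefore,
\[
K_{Z^\circ}+H=p^*(K_V+\Delta_L).
\]
For a Weil divisor $D$ on $V$, we have $p^*D\cdot H=D$ as cycles on $H\simeq V$. Indeed, this can be checked over the smooth locus of $V$. Since $H$ does not contain the vertex, (2) follows.

For (3), we may assume that the center of $E$ is contained in $H$. Let $x\in H\simeq V$ be a closed point of this center. Choose a rational function $\varphi$ on $V$ with ${\rm div}(\varphi)=e_xL$ near $x$. Then ${\rm div}(\varphi z^{e_x})=e_xH$ near $x\in Z$. Thus, $e_x\ord_E(H)$ is a positive integer, and $\ord_E(H)\geq 1/e_x\geq 1/e(L)$.
\end{proof}

\subsection{Sasakian manifolds}

In this subsection, we express the systolic ratio in algebraic terms. We follow the conventions of Boyer and Galicki~\cite{BG08}.

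\begin{definition}
A \emph{Sasakian manifold} $(M,\eta,J)$ consists of a manifold $M$ of dimension $2n-1$, a contact form $\eta$, and an integrable CR structure $J$ on $\mathcal{D}:=\ker\eta$. We require that the flow of the Reeb field $\xi$ preserves $J$ and that $g^T:=\frac12d\eta(\cdot,J\cdot)$ is positive definite on $\mathcal{D}$. The \emph{Sasakian metric} is $g:=\eta\otimes\eta+g^T$. A contact form is \emph{Sasakian} if such a $J$ exists.

The metric $g^T$ is transversely K\"ahler, with K\"ahler form $\frac12d\eta$. We denote its Ricci form by ${\rm Ric}^T$ and its scalar curvature by $S^T$. If $M$ is closed, then $\overline{S}$ denotes the average of $S^T$ with respect to $\eta\wedge(d\eta)^{n-1}$. The structure is \emph{quasi-regular} if the Reeb flow is periodic.
\end{definition}

The Reeb orbits are geodesics of $g$ of unit speed. A closed Sasakian manifold has a closed Reeb orbit, so $T(\eta)$ is finite. Moreover,
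\begin{equation}\label{eq:riem}
\Scal_g=S^T-2(n-1)
\qquad\text{and}\qquad
\vol(\eta)=2^{n-1}(n-1)!\,\Vol(M,g).
\end{equation}
For these facts, see~\cite[Chapter 7]{BG08}. We also need the structure theorem for quasi-regular Sasakian manifolds (see~\cite[Theorem 7.1.3 and \S 4.7]{BG08} and~\cite{Kol04}).

\begin{theorem}\label{thm:structure}
Let $(M,\eta,J)$ be a closed quasi-regular Sasakian manifold of dimension $2n-1$, and let $\ell$ be the minimal period of a general Reeb orbit. Then the space of orbits is a normal projective variety $V$ of dimension $n-1$. It carries an ample $\qq$-divisor $L$ such that:
\begin{enumerate}
\item the complex cone $M\times\rr_{>0}$ is equivariantly isomorphic to the complement of the vertex in the affine orbifold cone of $(V,L)$,
\item the isotropy group in $\rr/\ell\zz$ of the orbit $x\in V$ has order $e_x$, and
\item the orbifold forms $d\eta/\ell$ and ${\rm Ric}^T/2\pi$ represent the classes of $L$ and $-(K_V+\Delta_L)$, respectively.
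\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:dictionary}
In the setting of Theorem~\ref{thm:structure}, define $e$ and $\mu$ as in Theorem~\ref{thm:alg}. Then
\[
T(\eta)=\frac{\ell}{e},\qquad
\vol(\eta)=\ell^nL^{n-1},\qquad
\overline{S}=8\pi(n-1)\frac{\mu}{\ell}.
\]
In particular, $\rho(\eta)=(e^nL^{n-1})^{-1}$.
\end{lemma}

\begin{proof}
The orbit $x\in V$ has minimal period $\ell/e_x$, which gives the first equality. Integration along the orbits gives
\begin{align*}
\int_M\eta\wedge(d\eta)^{n-1}&=\ell^nL^{n-1},\\
\int_M\eta\wedge{\rm Ric}^T\wedge(d\eta)^{n-2}&=2\pi\ell^{n-1}\mu L^{n-1}.
\end{align*}
The transverse complex dimension is $n-1$ and the K\"ahler form is $\frac12d\eta$. Hence,
\[
{\rm Ric}^T\wedge(d\eta)^{n-2}=\frac{S^T}{4(n-1)}(d\eta)^{n-1}.
\]
The formula for $\overline{S}$ follows.
\end{proof}

The following lemma reduces our statements to the quasi-regular case. The approximation is due to Rukimbira (see~\cite[Theorem 7.1.10]{BG08}).

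\begin{lemma}\label{lem:approx}
Let $(M,\eta,J)$ be a closed Sasakian manifold. There exist quasi-regular Sasakian structures $(\eta_j,J)$, with the same cooriented contact structure, such that $\eta_j\rightarrow\eta$ smoothly and
\[
T(\eta)\leq\liminf_{j\rightarrow\infty}T(\eta_j).
\]
\end{lemma}

\begin{proof}
The closure of the Reeb flow in the isometry group of $g$ is a compact torus which preserves $\eta$ and $J$. Choose rational vectors $\xi_j$ in its Lie algebra which converge to $\xi$. For large $j$, the function $\eta(\xi_j)$ is positive. The form $\eta_j:=\eta/\eta(\xi_j)$ is invariant under $\xi_j$ and satisfies $\eta_j(\xi_j)=1$, so its Reeb field is $\xi_j$. Thus, $(\eta_j,J)$ is a quasi-regular Sasakian structure, and $\eta_j\rightarrow\eta$ smoothly.

To prove the inequality, we may pass to a subsequence and assume that $T(\eta_j)$ converges to a finite number $T_\infty$ equal to the lower limit. The fields $\xi_j$ converge in $C^1$ to a nowhere vanishing field on a compact manifold, so their periods are uniformly bounded away from zero. Hence, $T_\infty>0$. Choose a point $x_j$ on a shortest orbit of $\xi_j$. Any limit point of the sequence $x_j$ is fixed by the flow of $\xi$ at time $T_\infty$. Therefore, $T(\eta)\leq T_\infty$.
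\end{proof}

The next result is only used for Theorem~\ref{thm:links}. It follows from McLean's description of the minimal discrepancy in terms of Reeb orbits~\cite[Theorem 1.1]{McL16}, together with the fact that an isolated singularity is numerically $\qq$-Gorenstein if and only if the contact structure of its link has torsion first Chern class~\cite[\S 3]{McL16}. Smooth points are allowed.

\begin{theorem}\label{thm:mclean}
Let $(X;x)$ and $(X';x')$ be normal isolated singularities of dimension $n$ whose links are isomorphic as cooriented contact manifolds. Assume that the first Betti number of the link is zero and that $(X;x)$ is canonical. Then $(X';x')$ is numerically $\qq$-Gorenstein, and every divisor over $x'$ has non-negative discrepancy.
\end{theorem}

\subsection{Minimal model program}

In this subsection, we state the results from birational geometry that enter the proof. We use the terminology of~\cite{KM98}. A pair is \emph{$\epsilon$-lc} if all its log discrepancies are at least $\epsilon$. The following theorem is proved in~\cite{BCHM10}.

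\begin{theorem}\label{thm:bchm}
Let $(Y,B)$ be a $\qq$-factorial projective klt pair.
\begin{enumerate}
\item If $K_Y+B$ is not pseudo-effective, then a $(K_Y+B)$-MMP with scaling of an ample divisor ends with a Mori fiber space.
\item If $K_Y+B$ is big, then such an MMP ends with a minimal model.
\end{enumerate}
\end{theorem}

The next two theorems are due to Birkar.

\begin{theorem}[{\cite[Theorem 1.1]{Bir21}}]\label{thm:bab}
There exists a positive integer $t_n$, depending only on $n$, such that every terminal Fano variety $F$ with $1\leq\dim F\leq n$ has a very ample Cartier divisor $G$ with
\[
-K_F\cdot G^{\dim F-1}\leq t_n.
\]
\end{theorem}

Indeed, boundedness provides a very ample $G$ of bounded degree. If $d=\dim F$, then adjunction on a general curve section gives $-K_F\cdot G^{d-1}\leq(d-1)G^d+2$.

\begin{theorem}[{\cite[Theorem 1.1]{Bir23}}]\label{thm:eff}
There exists a positive integer $m_n$, depending only on $n$, with the following property. Let $Y$ be a projective $\frac12$-lc variety of dimension $n$. Let $D$ be a nef and big $\qq$-Cartier integral Weil divisor such that $D-K_Y$ is pseudo-effective. Then $|m_nD|$ defines a birational map. In particular, $D^n\geq m_n^{-n}$.
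\end{theorem}

Finally, we recall the Khovanskii--Teissier inequality~\cite[Theorem 1.6.1]{Laz04}. If $D$ and $P$ are nef $\qq$-divisors on a projective variety of dimension $n$, then
\begin{equation}\label{eq:kt}
D\cdot P^{n-1}\geq(D^n)^{\frac1n}(P^n)^{\frac{n-1}{n}}.
\end{equation}

\section{Lower bounds for the volume}

In this section, we prove Theorem~\ref{thm:alg}. The main step is the following proposition, which makes no assumption on the singularities beyond normality. We fix the constants
\[
a_n:=t_n+\frac32\qquad\text{and}\qquad c_n:=\frac{1}{2m_n}.
\]

\begin{proposition}\label{prop:key}
Let $Z$ be a normal projective variety of dimension $n$, and let $N$ be an effective ample $\qq$-Cartier $\qq$-divisor on $Z$. Assume that, for every prime divisor $E$ over $Z$, either $\ord_E(N)=0$ or $\ord_E(N)\geq 1$. Then
\[
K_Z\cdot N^{n-1}+a_nN^n\geq c_n(N^n)^{\frac{n-1}{n}}.
\]
\end{proposition}

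\begin{proof}
Let $\pi\colon Y\rightarrow Z$ be a projective log resolution of $(Z,N)$, and set $P:=\pi^*N$. The divisor $P$ is effective, semiample, and big. Its support has simple normal crossings, and its non-zero coefficients are at least one. The argument has three steps. The first two adapt arguments of Birkar (cf.~\cite[Section 4]{Bir23}).

\medskip

\textit{Step 1:} We show that $K_Y+t_nP$ is pseudo-effective.

\medskip

Assume otherwise. Since the pseudo-effective cone is closed, there is an effective ample $\qq$-divisor $A$ such that $K_Y+t_n(P+A)$ is not pseudo-effective. Set $Q:=P+A$, which is ample. In particular, $K_Y$ is not pseudo-effective.

We run a $K_Y$-MMP with scaling of $Q$. By Theorem~\ref{thm:bchm}, it ends with a Mori fiber space $Y'\rightarrow W$, where $Y'$ is $\qq$-factorial and terminal. Let $P'$, $A'$, and $Q'$ be the push-forwards to $Y'$, and let $\tau$ be the last scaling parameter. Then $K_{Y'}+\tau Q'$ is nef and numerically trivial over $W$. The scaling parameters do not increase, so each step is $(K_Y+\tau Q)$-non-positive. It follows that $K_Y+\tau Q$ is pseudo-effective. Hence, $\tau>t_n$.

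Let $F$ be a general fiber of $Y'\rightarrow W$. It is a terminal Fano variety of dimension $d\geq 1$, and
\[
-K_F\equiv\tau(P'|_F+A'|_F).
\]
The divisor $P'$ is big, so one of its components dominates $W$. This component has coefficient at least one in $P'$, and it restricts to a non-zero effective integral Weil divisor on $F$. Let $G$ be the divisor given by Theorem~\ref{thm:bab}. Then $P'|_F\cdot G^{d-1}\geq 1$ and $A'|_F\cdot G^{d-1}\geq 0$. We obtain
\[
t_n\geq-K_F\cdot G^{d-1}\geq\tau>t_n,
\]
which is a contradiction.

\medskip

\textit{Step 2:} We construct an integral adjoint divisor whose volume is bounded below.

\medskip

Set $s:=t_n+1$. By the first step, $K_Y+sP$ is big. Define
\[
\Theta:=\tfrac12\left(\lceil 2sP\rceil-2sP\right)
\qquad\text{and}\qquad
D:=2K_Y+\lceil 2sP\rceil=2(K_Y+\Theta+sP).
\]
The divisor $D$ is integral and big. The divisor $D-K_Y=K_Y+\lceil 2sP\rceil$ is also big. The coefficients of $\Theta$ lie in $[0,\frac12)$, and its support is contained in that of $P$. Since the non-zero coefficients of $P$ are at least one, we have $\Theta\leq\frac12P$. Thus,
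\begin{equation}\label{eq:round}
D\leq 2(K_Y+a_nP).
\end{equation}

Let $k\geq 2$ be sufficiently divisible, and let $\Gamma$ be $1/k$ times a general member of the base point free linear system $|ksP|$. The divisor $\Theta+\Gamma$ has simple normal crossing support and coefficients at most $\frac12$. Hence, $(Y,\Theta+\Gamma)$ is $\frac12$-lc. Moreover, $D\sim_\qq2(K_Y+\Theta+\Gamma)$.

By Theorem~\ref{thm:bchm}, this pair has a $\qq$-factorial minimal model $Y\dashrightarrow Y''$. Log discrepancies do not decrease along the MMP, so the resulting pair is $\frac12$-lc. In particular, the variety $Y''$ is $\frac12$-lc. The push-forward $D''$ of $D$ is a nef and big integral Weil divisor. The divisor $D''-K_{Y''}$ is big, as it is the push-forward of $D-K_Y$. By Theorem~\ref{thm:eff}, we conclude that
\begin{equation}\label{eq:vol}
(D'')^n\geq m_n^{-n}.
\end{equation}

\medskip

\textit{Step 3:} We compare intersection numbers.

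\medskip

Let $f\colon U\rightarrow Y$ and $h\colon U\rightarrow Y''$ be a common resolution. Since $Y\dashrightarrow Y''$ is a $D$-MMP, the divisor $f^*D-h^*D''$ is effective. Both $h^*D''$ and $f^*P$ are nef. By~\eqref{eq:round}, \eqref{eq:kt}, and~\eqref{eq:vol}, we have
\[
2(K_Y+a_nP)\cdot P^{n-1}\geq D\cdot P^{n-1}
\geq h^*D''\cdot(f^*P)^{n-1}
\geq\frac{1}{m_n}(P^n)^{\frac{n-1}{n}}.
\]
The projection formula gives $P^n=N^n$ and $K_Y\cdot P^{n-1}=K_Z\cdot N^{n-1}$. Dividing by two, we obtain the statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Let $Z$ be the projective orbifold cone of $(V,L)$, let $H$ be the divisor at infinity, and set $N:=eH$. By Lemma~\ref{lem:cone}(3), the divisor $N$ satisfies the hypothesis of Proposition~\ref{prop:key}. By parts (1) and (2) of the same lemma, we have $N^n=e^nL^{n-1}$ and
\[
K_Z\cdot N^{n-1}=-e^{n-1}(\mu+1)L^{n-1}\leq-\frac{\mu}{e}N^n.
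\]
Hence, Proposition~\ref{prop:key} gives
\[
\left(a_n-\frac{\mu}{e}\right)N^n\geq c_n(N^n)^{\frac{n-1}{n}}.
\]
It remains to divide by $N^n$.
\end{proof}

\section{Short Reeb orbits and closed geodesics}

In this section, we prove the three theorems on Sasakian manifolds. We set
\[
C_n:=\frac{a_n}{c_n}\qquad\text{and}\qquad b_n:=\frac{1}{8\pi(n-1)c_n}.
\]

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\Phi(\eta):=\vol(\eta)^{-1/n}+b_n\overline{S}$. First, assume that the structure is quasi-regular. By Lemma~\ref{lem:dictionary} and Theorem~\ref{thm:alg}, we have
\[
T(\eta)\Phi(\eta)=\left(e^nL^{n-1}\right)^{-1/n}+\frac{\mu}{c_ne}\leq C_n.
\]

We turn to the general case. If $\Phi(\eta)\leq 0$, then there is nothing to prove, so we assume that $\Phi(\eta)>0$. Let $\eta_j$ be the sequence given by Lemma~\ref{lem:approx}. Since the convergence is smooth, we have $\Phi(\eta_j)\rightarrow\Phi(\eta)$. By the quasi-regular case,
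\[
T(\eta)\leq\liminf_{j\rightarrow\infty}T(\eta_j)
\leq\lim_{j\rightarrow\infty}\frac{C_n}{\Phi(\eta_j)}=\frac{C_n}{\Phi(\eta)}.
\]
If $\overline{S}\geq 0$, then $\Phi(\eta)\geq\vol(\eta)^{-1/n}$, and so $\rho(\eta)\leq C_n^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gromov}]
A shortest closed Reeb orbit is a simple closed geodesic of length $T:=T(\eta)$. By~\eqref{eq:riem}, the hypothesis says that $\overline{S}\geq2(n-1)$. Both summands in Theorem~\ref{thm:main} are therefore positive, and each one gives a bound:
\[
T^n\leq 2^{n-1}(n-1)!\,C_n^n\Vol(M,g)
\qquad\text{and}\qquad
T\leq\frac{C_n}{2(n-1)b_n}=4\pi a_n.
\]
The first inequality is the estimate with exponent $1/n$. Multiplying it by the $(n-1)$-st power of the second one, we get
\[
T^{2n-1}\leq(8\pi a_n)^{n-1}(n-1)!\,C_n^n\Vol(M,g).
\]
This is the estimate with exponent $1/(2n-1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:links}]
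By Theorem~\ref{thm:main}, it suffices to show that $\overline{S}\geq 0$. The number $\overline{S}$ does not change when we pass to a finite cover of $M$. Replacing the singularity with its index one cover, we may assume that it is canonical. The fundamental group of $M$ is finite by~\cite{Bra21}, so the first Betti number of $M$ is zero. By Lemma~\ref{lem:approx} and the continuity of $\overline{S}$, we may also assume that $\eta$ is quasi-regular.

Let $(V,L)$ be as in Theorem~\ref{thm:structure}, and let $(X';x')$ be its affine orbifold cone. This is a normal isolated singularity with contact link $(M,\mathcal{D})$. By Theorem~\ref{thm:mclean}, all the discrepancies over $x'$ are non-negative.

The class $c_1(\mathcal{D})$ is torsion, and rationally it is the pull-back of $-(K_V+\Delta_L)$. By the Gysin sequence, the kernel of $H^2(V,\qq)\rightarrow H^2(M,\qq)$ is spanned by $L$. Hence, $-(K_V+\Delta_L)\equiv\mu L$. Consider the partial resolution
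\[
\widetilde{X}:=\Spec_V\bigoplus_{k\geq0}\mathcal{O}_V(\lfloor kL\rfloor)\longrightarrow X',
\]
with exceptional divisor $E\simeq V$ and projection $p\colon\widetilde{X}\rightarrow V$. The computation in the proof of Lemma~\ref{lem:cone}, with $-L$ in place of $L$, gives
\[
E\sim_\qq-p^*L\qquad\text{and}\qquad K_{\widetilde{X}}+E=p^*(K_V+\Delta_L).
\]
Thus, $K_{\widetilde{X}}\equiv(\mu-1)E$ over $X'$, so the discrepancy of $E$ is $\mu-1$. We conclude that $\mu\geq1$. By Lemma~\ref{lem:dictionary}, we have $\overline{S}>0$.
\end{proof}

\section{Examples}\label{sec:ex}

In this section, we examine the hypotheses and the constants of Theorem~\ref{thm:main}. The first two examples are Brieskorn manifolds. Let $k_0,\dots,k_n\geq2$ be integers, let $d:=\lcm(k_0,\dots,k_n)$, and let $w_i:=d/k_i$. The link $\Sigma(k_0,\dots,k_n)$ of
\[
\{z_0^{k_0}+\dots+z_n^{k_n}=0\}\subset\cc^{n+1}
\]
has a quasi-regular Sasakian structure whose Reeb flow acts with weights $w_i$ (see~\cite[Chapter 9]{BG08}). A point of the link has at least two non-zero coordinates, and for each pair of indices there is a point at which only these two coordinates are non-zero. Set $\Lambda:=\min_{i\neq j}\lcm(k_i,k_j)$. Then
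\[
e=\max_{i\neq j}\gcd(w_i,w_j)=\frac{d}{\Lambda},\qquad
L^{n-1}=\frac{d}{w_0\cdots w_n},\qquad
\mu=d\left(\sum_{i=0}^n\frac{1}{k_i}-1\right).
\]
By Lemma~\ref{lem:dictionary}, the systolic ratio equals
\begin{equation}\label{eq:brieskorn}
\rho=\frac{\Lambda^n}{k_0\cdots k_n}.
\end{equation}

\begin{example}
This example shows that the curvature term cannot be omitted. Fix $n\geq2$. For $x$ large, choose distinct primes $k_0,\dots,k_n$ in the interval $[x,2x]$. Then $\Lambda\geq x^2$, so~\eqref{eq:brieskorn} gives
\[
\rho\geq\frac{x^{2n}}{(2x)^{n+1}}=\frac{x^{n-1}}{2^{n+1}}.
\]
This tends to infinity with $x$. For $n\geq3$, all these manifolds are homeomorphic to $S^{2n-1}$ by~\cite{Bri66}. Hence, the assumption on the contact structure in Theorem~\ref{thm:links} cannot be replaced with an assumption on the homeomorphism type.
\end{example}

\begin{example}
This example shows that the bound for $\rho$ must depend on the dimension, even when $\overline{S}>0$. Let $x$ be a large integer, let $n=2x-1$, and take the exponents $x+1,x+2,\dots,3x$. The sum of their reciprocals tends to $\log3>1$, so $\overline{S}>0$. The least common multiple of two distinct exponents is larger than $2x$. By~\eqref{eq:brieskorn} and Stirling's formula,
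\[
\rho\geq\frac{(2x)^{2x-1}\,x!}{(3x)!}
\sim\frac{1}{2\sqrt{3}\,x}\left(\frac{4\exp(2)}{27}\right)^x.
\]
Since $4\exp(2)>27$, the systolic ratio grows exponentially with $n$ along this sequence.
\end{example}

\begin{example}
Finally, we compute the optimal constant in dimension three. Let $n=2$ and $\overline{S}\geq0$. Assume first that the structure is quasi-regular. Then $V$ is a smooth curve with $\deg(K_V+\Delta_L)\leq0$. Either there are at most two orbifold points, or their orders form one of the tuples
\[
(2,2,k),\ (2,3,3),\ (2,3,4),\ (2,3,5),\ (2,3,6),\ (2,4,4),\ (3,3,3),\ (2,2,2,2).
\]
Let $r$ be the least common multiple of the orders. Then $\deg L\geq1/r$, so $\rho\leq r/e^2$. We have $r\leq e^2$ in every case except $(2,3,5)$, for which $r/e^2=6/5$.

If the structure is irregular, then the closure of the Reeb flow has dimension at least two. The base orbifolds of the approximations in Lemma~\ref{lem:approx} then admit a non-trivial holomorphic circle action, so they have at most two orbifold points. Passing to the limit gives $\rho\leq1$.

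Therefore, every closed Sasakian $3$-manifold with $\overline{S}\geq0$ satisfies $\rho\leq6/5$. By~\eqref{eq:brieskorn}, equality holds for the Poincar\'e sphere $\Sigma(2,3,5)$.
\end{example}

\end{document}
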